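\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\newtheorem{thm}{Theorem}
\newtheorem*{restated}{Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{hypothesis}[theorem]{Hypothesis}
\theoremstyle{definition}
\newtheorem{defin}{Definition}
\numberwithin{equation}{section}
\newcommand{\F}{\mathbb F}
\newcommand{\E}{\mathbb E}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cN}{\mathcal N}
\newcommand{\eps}{\varepsilon}
\newcommand{\rep}[1]{\langle #1\rangle}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\SDP}{SDP}

\title{Polynomial-Round Integrality Gaps for Small-Set Expansion\\ via Random Quotients of the Hypercube}
\author{Claude}
\date{Autonomous unpublished manuscript}

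\begin{document}
\maketitle

\begin{abstract}
We prove that the basic semidefinite program for Small-Set Expansion, strengthened by $N^{\Omega(1)}$ rounds of Sherali--Adams, cannot distinguish expansion $\eps$ from expansion $1-\eps$ on $N$-vertex graphs of bounded degree. This hierarchy captures the subexponential algorithm for the problem, and $N^{O(\eps)}$ rounds do suffice, so polynomial growth is the correct order. The closest earlier gap, built from the short code, survives $\exp((\log\log N)^{\Theta(1)})$ rounds. Our instances come from lazy random walks on a quotient of the hypercube by a random subspace.
\end{abstract}

\section{Introduction}

Let $G$ be a regular graph on a set $V$ of $N$ vertices. We identify $G$ with its random walk matrix. A set $S\subseteq V$ has volume $\vol(S)=|S|/N$, and its expansion is the probability of leaving it in one step:
\[
\phi(S)=\frac1{|S|}\sum_{x\in S,\,y\notin S}G_{xy}.
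\]
The small-set expansion problem asks for an approximation to the expansion profile
\[
\phi_G(\delta)=\min_{0<\vol(S)\le\delta}\phi(S).
\]
Raghavendra and Steurer conjectured that even the crudest approximation is intractable.

\begin{hypothesis}[\cite{RS10}]\label{hyp}
For every $\eps>0$ there is a $\delta>0$ for which it is NP-hard to tell whether some set of volume $\delta$ has expansion at most $\eps$, or all sets of volume $\delta$ have expansion at least $1-\eps$.
\end{hypothesis}

The hypothesis implies the Unique Games Conjecture \cite{RS10}, and it is equivalent to a version of that conjecture on small-set expanders \cite{RST12}. Raghavendra and Schramm \cite{RS14} showed that lazy random walks amplify a much weaker gap for the problem to a constant one. A proof of the Unique Games Conjecture has recently been announced \cite{Ope26}, but Hypothesis~\ref{hyp} is not known to follow from it.

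Together with the exponential time hypothesis, Hypothesis~\ref{hyp} predicts that the subexponential algorithm of Arora, Barak and Steurer \cite{ABS10} is qualitatively optimal. In particular, every standard hierarchy of convex relaxations should need $N^{\Omega(1)}$ rounds. In this work, we prove this prediction for the hierarchy that combines the basic semidefinite program with Sherali--Adams constraints.

\begin{defin}\label{def:sdp}
An \emph{$R$-round solution of volume $\delta$} gives, for each $T\subseteq V$ with $|T|\le R$, a distribution of bits $X_T=(X_x)_{x\in T}$ such that:
\begin{itemize}
\item The distribution for $T'\subseteq T$ is the marginal of the distribution for $T$.
\item If $|T|<R$ and $\sigma\in\{0,1\}^T$, then $\sum_{x\in V}\Pr[X_T=\sigma,\,X_x=1]=\delta N\Pr[X_T=\sigma]$.
\item The $N\times N$ matrix of covariances $\mathrm{Cov}(X_x,X_y)$ is positive semidefinite.
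\end{itemize}
Its value is $\frac1{\delta N}\sum_{x,y}G_{xy}\Pr[X_x=1,X_y=0]$. We write $\SDP_R(G,\delta)$ for the least possible value.
\end{defin}

Polynomial lower bounds have long been known when the semidefinite constraint is dropped \cite{CMM09}, but a single eigenvalue computation solves those instances. With the semidefinite constraint, Raghavendra and Steurer \cite{RS09} and Khot and Saket \cite{KS09} obtained gaps for Unique Games and related problems that survive $(\log\log N)^{\Omega(1)}$ rounds. Barak, Gopalan, H{\aa}stad, Meka, Raghavendra and Steurer \cite{BGH15} replaced the noisy cube by a smaller small-set expander, the short code graph, and reached $\exp((\log\log N)^{\Theta(1)})$ rounds. They singled out $N^{\Omega(1)}$ rounds as the prediction to be verified. Our main result verifies it for Small-Set Expansion.

\begin{thm}\label{thm:main}
For all $\eps,\eta\in(0,1)$ there is a $\delta_0>0$ with the following property. For every $\delta=2^{-k}\le\delta_0$ there are $c>0$ and infinitely many regular graphs $G$ such that, with $N$ the number of vertices,
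\[
\phi_G(\delta_0)\ge1-\eta\qquad\text{and}\qquad \SDP_{N^c}(G,\delta)\le\eps .
\]
The degree of $G$ can be bounded in terms of $\eta$ alone.
\end{thm}

Note that $\delta$ is a constant, and that it may be arbitrarily smaller than the volume $\delta_0$ up to which all sets expand. Only the value of $c$ can be improved, since the gap closes after $N^{O(\eps)}$ rounds (Proposition~\ref{prop:upper}). The theorem does not prove Hypothesis~\ref{hyp}, and it does not cover the sum-of-squares hierarchy; see Appendix~\ref{app:sos}.

Technically, we divide the cube $\F_2^n$ by a random subspace of dimension $m\approx p\log(1/p)\,n/16$, for a small constant $p$. Up to radius $\Omega(n)$ the quotient looks like the cube, which can be partitioned into tiny subcubes by cutting a $p$ fraction of its edges. This partition supplies the local distributions. Its correlation kernel is spread over $2^{\Omega(p\log(1/p)n)}$ characters, and enough of them survive in the quotient to satisfy the semidefinite constraint. On the other hand, $2^m$ exceeds $2^{O(pn)}$ by a wide margin, and we show that this forces all sufficiently small sets to expand at a rate much larger than $p$. Lazy random walks then turn the ratio between the two rates into the gap $\eps$ versus $1-\eta$, as in \cite{RS14}.

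Several ingredients come from earlier work. The passage from codes and hypercontractivity to small-set expansion follows \cite{BGH15}. Cayley graphs of codes with exponentially many light words were used for eigenvalue multiplicities in \cite{DJR24}. Entropy proofs of hypercontractivity go back to \cite{FR01}; ours also uses the conditioning argument of \cite{Mon08,RT12} and a fingerprinting procedure in the spirit of \cite{KW82}. Building consistent local distributions from locally defined Gaussians is an idea of \cite{CMM09}. The potential function in Lemma~\ref{lem:period} is modeled on \cite{GHSZ02}.

\section{Preliminaries}

Vectors in $\F_2^n$ are identified with subsets of $[n]$, so $|x|$ is the Hamming weight. We write $\chi_\alpha(x)=(-1)^{\alpha\cdot x}$. Norms and inner products of functions use the uniform probability measure. Logarithms and entropies are in base $2$.

\paragraph{Lazy Random Walks on Quotients.}
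Let $\cD\subseteq\F_2^n$ be a subspace. The lazy walk on $\F_2^n/\cD$ stays put with probability $1/2$ and otherwise adds a uniformly random unit vector.

\begin{fact}\label{fact:eig}
The characters $\chi_\alpha$ with $\alpha\in\cD^\perp$ form an orthonormal eigenbasis for the $t$-step lazy walk on $\F_2^n/\cD$. The eigenvalue of $\chi_\alpha$ is $(1-|\alpha|/n)^t$.
\end{fact}

\paragraph{Positive Definite Functions.}
A function $\Psi$ on $\F_2^n/\cD$ is \emph{positive definite} if it is a nonnegative combination of characters. In that case the matrix $(\Psi(u+v))_{u,v}$ is positive semidefinite.

\begin{fact}\label{fact:pd}
If $\Psi$ is positive definite on $\F_2^n$, then $a\mapsto\sum_{y\in\cD}\Psi(a+y)$ is positive definite on $\F_2^n/\cD$.
\end{fact}
\begin{proof}
The sum multiplies $\chi_\alpha$ by $|\cD|$ if $\alpha\in\cD^\perp$, and by $0$ otherwise.
\end{proof}

For $p\in(0,1)$, a \emph{$p$-mixture} is a function $\Phi(j)=\sum_s w_s\rho_s^{\,j}$ of $j\ge0$, where the sum is countable, $w_s\ge0$, $\sum_sw_s\le1$ and $0\le\rho_s\le1-p$.

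\paragraph{Gaussian Signs.}
Let $\psi(z)=\frac2\pi\arcsin z$. This function is odd, and its Taylor coefficients are nonnegative and sum to $1$. By Sheppard's formula, the signs of two standard Gaussians with correlation $z$ have correlation $\psi(z)$.

\paragraph{Organization.}
Section~\ref{sec:hyper} proves a hypercontractive inequality for linear codes. Section~\ref{sec:quot} constructs the quotient, and Section~\ref{sec:local} constructs the local distributions on it. Theorem~\ref{thm:main} is proved in Section~\ref{sec:gap}, except for the degree bound, which is in Appendix~\ref{app:degree}. Appendix~\ref{app:upper} contains the upper bound on the number of rounds, and Appendix~\ref{app:sos} discusses stronger hierarchies.

\section{Hypercontractivity of light codewords}\label{sec:hyper}

For functions of degree $d$ on the cube, Bonami's inequality gives $\E f^4\le9^d(\E f^2)^2$. We will need $d=\Omega(n)$ and a constant that does not grow with $n$. This is possible when the spectrum lies in a code whose light words do not cluster.

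\begin{theorem}\label{thm:hyper}
For every $\tau\in(0,1)$ there are constants $\Lambda\ge2$ and $C_0$ such that the following holds. Let $\cC\subseteq\F_2^n$ be a linear code and let $d\ge1$ be real. Suppose that for every $U\subseteq[n]$ with $|U|\le\Lambda d$, at most $A$ words $x\in\cC$ satisfy $|x|\le2d$ and $|x\setminus U|\le\tau d$. Then every $f=\sum_{y\in\cC,\,|y|\le d}\hat f(y)\chi_y$ satisfies
\[
\E f^4\le C_0A\,(\E f^2)^2 .
\]
\end{theorem}

The proof uses two lemmas. Given sets $x,Y_1,\dots,Y_j$ and a string $u\in\{0,1\}^j$, define the \emph{cell}
\[
S_u=\{i\in x:\ \text{for all } r,\ i\in Y_r\iff u_r=1\}.
\]
Let $\cN$ be the set of nonconstant strings in $\{0,1\}^j$.

\begin{lemma}\label{lem:cells}
For every $j\ge2$ there is a constant $B_j$ with the following property. For every set $x$ and every distribution $\mu$ on subsets of $[n]$, there are exchangeable random sets $Y_1,\dots,Y_j$ such that $|S_u|\le2|x|/j$ always holds for all $u\in\cN$, and
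\[
\Pr[Y_1=y,\,Y_2=y']\le B_j\,\mu(y)\mu(y')\qquad\text{for all }y,y'.
\]
\end{lemma}

\begin{proof}
We may assume $x\neq\emptyset$. Put $\ell_0=4^{j+1}j^6$. Let $Y\sim\mu$, let $\omega(i)$ indicate $i\in Y$, and let $i_1,i_2,\dots$ be independent uniform elements of $x$. The numbers
\[
h_\ell=H\big(\omega(i_{\ell+1})\mid i_1,\dots,i_{\ell+1},\omega(i_1),\dots,\omega(i_\ell)\big)
\]
lie in $[0,1]$. The difference $h_\ell-h_{\ell+1}$ is the average over $i,i'\in x$ of $I(\omega(i);\omega(i'))$, conditioned on $i_1,\dots,i_\ell$ and their bits. It is at most $1/\ell_0$ for some $\ell<\ell_0$. Fix $i_1,\dots,i_\ell$ for which this bound still holds.

By Markov's inequality, some outcome of these $\ell$ bits has probability at least $2^{-\ell_0}$ and leaves average mutual information at most $2/\ell_0$. Let $\mu'\le2^{\ell_0}\mu$ be $\mu$ conditioned on that outcome. By Pinsker's inequality, the total variation distance between the law of $(\omega(i),\omega(i'))$ under $\mu'$ and the product of its marginals is at most $\ell_0^{-1/2}$ on average.

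Draw $Y_1,\dots,Y_j$ independently from $\mu'$. Suppose $u\in\cN$ has $s$ ones. Then $\Pr[i\in S_u]$ has the form $z^s(1-z)^{j-s}$, which is at most $\binom js^{-1}\le1/j$. The variance of $|S_u|/|x|$ is at most $j\ell_0^{-1/2}$. Chebyshev's inequality gives $\Pr[|S_u|>2|x|/j]\le j^3\ell_0^{-1/2}=2^{-j-1}$. So with probability at least $1/2$, no cell with $u\in\cN$ is too large. Condition on this symmetric event and take $B_j=2^{2\ell_0+1}$.
\end{proof}

The second lemma gives a random set a fingerprint that nearly covers it. Almost all the information in the fingerprint is already known to anyone who holds a small superset.

\begin{lemma}\label{lem:finger}
Let $\sigma,\gamma\in(0,1)$ and $\lambda=\sigma^{-1}(2/\sigma)^{1/\gamma}$. Let $S$ be a random subset of $[n]$ with $|S|\le d$. There is a channel, determined by the law of $S$, that maps $S$ to a random variable $W$ with these properties.
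\begin{enumerate}
\item $W$ determines a set $U(W)$ such that always $|U(W)|\le\lambda d$ and $|S\setminus U(W)|\le\sigma d$.
\item If $O$ is conditionally independent of $W$ given $S$, and $O$ determines a superset of $S$ of size at most $d$, then $I(W;S\mid O)\le\gamma I(W;S)+1$.
\end{enumerate}
\end{lemma}

\begin{proof}
We grow a sequence $w$ of elements of $S$, starting from the empty sequence. For each reachable $w$ let
\[
U(w)=\{i:\ \Pr[i\in S\mid\text{the process reaches }w]\ge1/\lambda\}.
\]
Then $|U(w)|\le\lambda d$. If $|S\setminus U(w)|\le\sigma d$, stop and output $W=w$. Otherwise append a uniform element of $S\setminus U(w)$. The elements of $w$ belong to $U(w)$, so the process terminates. This proves the first property.

Let $\ell$ be the expected length of $W$. Given only that $w$ was reached, any particular element is appended next with probability at most $1/(\lambda\sigma d)$. Hence $H(W)\ge\ell\log(\lambda\sigma d)$. Given $S$, every choice is uniform among between $\sigma d$ and $d$ options, so
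\[
\ell\log(\sigma d)\le H(W\mid S)\le\ell\log d .
\]
Thus $I(W;S)\ge\ell\log(\lambda\sigma)$. Given $O$, we can describe $W$ by its length in unary and the positions of its entries in the superset. So $H(W\mid O)\le\ell\log(2d)+1$, and
\[
I(W;S\mid O)=H(W\mid O)-H(W\mid S)\le\ell\log(2/\sigma)+1\le\gamma I(W;S)+1 .\qedhere
\]
\end{proof}

The intuition for Theorem~\ref{thm:hyper} is as follows. A large fourth moment produces codewords $X=Y_1+Z_1=Y_2+Z_2$ for which the uncertainty of $X$ given $(Y_1,Z_2)$ far exceeds $I(Y_1;Z_2)$. The part of $X$ missed by $Y_1\cup Z_2$ has the same distribution as the part covered twice, and the latter is information common to $Y_1$ and $Z_2$. So the two quantities should be comparable. The code lets us omit one small cell when describing $X$, and this saving pays for all the error terms.

\begin{proof}[Proof of Theorem~\ref{thm:hyper}]
Set $j=\lceil8/\tau\rceil$, $\sigma=\tau2^{-j-1}$ and $\gamma=1/(3j2^j)$. Take $\lambda$ from Lemma~\ref{lem:finger} and put $\Lambda=2+2^j\lambda$.

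Normalize $\E f^2=1$ and write $b_y=|\hat f(y)|$. Let $\rho(x)=\sum_yb_yb_{x+y}$ and $m_4=\sum_x\rho(x)^2$, so that $\E f^4\le m_4$. Draw $X$ with $\Pr[X=x]=\rho(x)^2/m_4$. Given $X=x$, draw $Y_1,\dots,Y_j$ by Lemma~\ref{lem:cells} with $\mu(y)=b_yb_{x+y}/\rho(x)$. Put $Z_r=X+Y_r$ and $\Omega=(X,Y_1,\dots,Y_j)$. Then $|Y_r|,|Z_r|\le d$, and $X$ is a codeword of weight at most $2d$. Every coordinate of $X$ lies in exactly one of $Y_r$ and $Z_r$. Every cell $S_u$ with $u\in\cN$ has size at most $4d/j\le\tau d/2$.

For $r\ne s$ we have $\Pr[X=x,Y_r=y,Y_s=y']\le B_j\,b_yb_{x+y}b_{y'}b_{x+y'}/m_4$. Since $(b_y^2)_y$ is a probability distribution, $\E\log(1/b_Y^2)\ge H(Y)$ for every random $Y$. Using exchangeability we get
\[
H(X,Y_r,Y_s)\ge\log(m_4/B_j)+H(Y_r)+H(Z_s).
\]
The triples $(X,Y_r,Y_s)$ and $(X,Y_r,Z_s)$ determine each other, so this reads
\begin{equation}\label{eq:excess}
\log(m_4/B_j)\le H(X\mid Y_r,Z_s)-I(Y_r;Z_s).
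\end{equation}

Next apply Lemma~\ref{lem:finger} to each cell $S_u$ with $u\in\cN$, running the channels independently given $\Omega$. For $P\subseteq\cN$ write $W_P=(W_u)_{u\in P}$ and
\[
F(P)=I(W_P;\Omega)=H(W_P)-\sum_{u\in P}H(W_u\mid\Omega),\qquad
\Delta=\sum_{u\in\cN}\big(\gamma F(\{u\})+1\big).
\]
The function $F$ is monotone and submodular. Suppose that a function $O$ of $\Omega$ determines a superset of size at most $d$ for each $S_u$ with $u\in P$. Then
\begin{equation}\label{eq:cost}
I(W_P;\Omega\mid O)\le\sum_{u\in P}I(W_u;\Omega\mid O)\le\Delta .
\end{equation}
Let $D_{rs}=\{u\in\cN:u_r=1,\ u_s=0\}$. The cells indexed by $D_{rs}$ make up $X\cap Y_r\cap Z_s$, and those indexed by $D_{sr}$ make up $X\setminus(Y_r\cup Z_s)$. By exchangeability, $F(D_{rs})=F(D_{sr})$.

We now bound the two terms of \eqref{eq:excess}. For $W=W_{D_{rs}}$, inequality \eqref{eq:cost} applies with $O=Y_r$ and with $O=Z_s$. Therefore
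\begin{equation}\label{eq:common}
I(Y_r;Z_s)\ge I(W;Y_r)+I(W;Z_s)-I(W;Y_r,Z_s)\ge F(D_{rs})-2\Delta .
\end{equation}
For the other term, fix any $u\in D_{sr}$. Put $P=D_{sr}\setminus\{u\}$, $Q=\cN\setminus D_{sr}$ and $O=(Y_r,Z_s)$. The set $Y_r\cup Z_s\cup\bigcup_{v\in P}U(W_v)$ has size at most $\Lambda d$. It misses at most $|S_u|+2^j\sigma d\le\tau d$ coordinates of $X$. The hypothesis on $\cC$ gives $H(X\mid O,W_P)\le\log A$. Each cell indexed by $Q$ lies in $Y_r$ or in $Z_s$, so \eqref{eq:cost} applies to $Q$. Hence
\begin{align}
H(X\mid O)&\le\log A+I(\Omega;W_Q\mid O)+I(\Omega;W_P\mid W_Q,O)\notag\\
&\le\log A+\Delta+I(\Omega;W_P\mid W_Q)\notag\\
&=\log A+\Delta+F(\cN\setminus\{u\})-F(\cN\setminus D_{sr}).\label{eq:describe}
\end{align}
The second line uses that $O$ is a function of $\Omega$.

Define $\kappa(P)=F(P)+F(\cN\setminus P)-F(\cN)$ and
\[
g=\log A+3\Delta-\log(m_4/B_j).
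\]
Combining \eqref{eq:excess}, \eqref{eq:common} and \eqref{eq:describe}, we find that for all $r\ne s$ and $u\in D_{sr}$,
\[
\kappa(D_{sr})+\big(F(\cN)-F(\cN\setminus\{u\})\big)\le g .
\]
Both terms on the left are nonnegative, so each is at most $g$. The function $\kappa$ is nonnegative and submodular, and thus $\kappa(P\cap P')\le\kappa(P)+\kappa(P')$. Every singleton $\{u\}\subseteq\cN$ is an intersection of $j-1$ sets $D_{sr}$. It follows that
\[
F(\{u\})=\kappa(\{u\})+F(\cN)-F(\cN\setminus\{u\})\le jg .
\]
Summing over $u$ gives $3\Delta\le g+3\cdot2^j$. By the definition of $g$, this says $\log(m_4/B_j)\le\log A+3\cdot2^j$. The theorem holds with $C_0=8^{2^j}B_j$.
\end{proof}

\section{Random quotients of the hypercube}\label{sec:quot}

Put $L=n/16$. For a coset $u\in\F_2^n/\cD$, let $|u|$ be the least weight of a representative. Suppose that all nonzero words of $\cD$ have weight greater than $4L$. Then a coset with $|u|\le2L$ has a unique representative $\rep u$ of weight at most $2L$. Moreover
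\begin{equation}\label{eq:add}
\rep{u+v}=\rep u+\rep v\qquad\text{whenever }|u|,|v|\le L .
\end{equation}

\begin{theorem}\label{thm:quot}
For every $K\ge2$ and every sufficiently small $p>0$ there is a constant $C_1=C_1(K,p)$ such that the following holds. Fix $k\ge1$ and finitely many $p$-mixtures. For all large $n$ there are subspaces $\cD_0\subset\cD\subset\F_2^n$ with $\dim\cD=\dim\cD_0+k\le n/10$ such that:
\begin{enumerate}
\item Every nonzero word of $\cD$ has weight greater than $4L$.
\item If the spectrum of $f$ lies in $\{\alpha\in\cD_0^\perp:|\alpha|\le Kpn\}$, then $\E f^4\le C_1(\E f^2)^2$.
\item For each given mixture $\Phi$ and each $\xi\in\cD_0^\perp$, define $\Gamma$ on $\F_2^n/\cD$ by $\Gamma(u)=\chi_\xi(\rep u)\Phi(|u|)$ if $|u|\le L$, and $\Gamma(u)=0$ otherwise. Then there is a positive definite $\Psi$ with $\|\Psi-\Gamma\|_\infty\le e^{-pn/20}$.
\end{enumerate}
\end{theorem}

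The third property needs a bound that holds on every coset, which the next lemma provides.

\begin{lemma}\label{lem:period}
Let $F:\F_2^n\to\mathbb R$ satisfy $\E F=0$ and $|F|\le1/\lambda$. Let $y_1,\dots,y_m$ be independent and uniform. With probability at least $1-2\cdot3^m\lambda^2\,\E F^2$,
\[
\Big|\sum_{b\in\F_2^m}F\Big(a+\sum_ib_iy_i\Big)\Big|\le\frac{n+1}\lambda\qquad\text{for all }a\in\F_2^n.
\]
\end{lemma}

\begin{proof}
Let $F_0=F$ and $F_i(a)=F_{i-1}(a)+F_{i-1}(a+y_i)$. Put $v_i=\E_ae^{\lambda F_i(a)}-1$. Jensen's inequality gives $v_i\ge0$, and $v_0\le\lambda^2\E F^2$ because $e^z\le1+z+z^2$ for $|z|\le1$.

Averaging over $y_i$ gives $\E_{y_i}[1+v_i]=(1+v_{i-1})^2$. So $\E_{y_i}v_i\le3v_{i-1}$ whenever $v_{i-1}\le1$. The sequence $3^{-i}v_i$, stopped when $v_i$ first exceeds $1$, is therefore a nonnegative supermartingale. Hence $\Pr[v_m>1]\le3^mv_0$. If $v_m\le1$, then $e^{\lambda F_m(a)}\le2^{n+1}$ for every $a$. Apply the same argument to $-F$.
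\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:quot}]
Let $m=\lfloor\frac{pn}{16}\log\frac1p\rfloor$, so that $m+k\le n/10$ for large $n$. Draw $y_1,\dots,y_{m+k}$ independently and uniformly. Let $\cD_0$ be the span of the first $m$ and $\cD$ the span of all of them. We show that each property holds with probability $1-o(1)$.

\paragraph{Distance.}
A fixed nontrivial combination of the $y_i$ has weight at most $n/4$ with probability at most $e^{-n/8}$. There are at most $2^{n/10}$ combinations. A union bound gives the first property, and also the linear independence of the $y_i$.

\paragraph{Hypercontractivity.}
Let $d=Kpn$ and $\tau=1/(64K)$, and take $\Lambda,C_0$ from Theorem~\ref{thm:hyper}. Fix $U$ with $|U|\le\Lambda d$. The number of vectors $x$ with $|x|\le2d$ and $|x\setminus U|\le\tau d$ is at most
\[
(e\Lambda)^{2Kpn}\,(64e/p)^{pn/64}\le2^{m/2},
\]
provided $p$ is small in terms of $K$. Any $h$ linearly independent vectors all lie in $\cD_0^\perp$ with probability $2^{-hm}$. Take $h=\lceil128/p\rceil$, so that $hm\ge4n$. The probability that some $U$ admits $h$ independent such vectors in $\cD_0^\perp$ is at most $2^n2^{-hm/2}\le2^{-n}$. Otherwise Theorem~\ref{thm:hyper} applies to $\cD_0^\perp$ with $A=2^h$, and we take $C_1=2^hC_0$.

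\paragraph{Positive Definiteness.}
We have $\rho^{|a|}=\E\chi_\alpha(a)$ when the coordinates of $\alpha$ are independent with mean $\beta=(1-\rho)/2$. Hence $\Phi(|a|)=\sum_\alpha\pi(\alpha)\chi_\alpha(a)$, where $\pi$ has total mass at most $1$ and is a mixture of such product measures with $\beta\in[p/2,1/2]$. Define
\[
\tilde\Phi(a)=\sum_{|\alpha|\ge pn/4}\pi(\alpha)\chi_\alpha(a).
\]
By the Chernoff bound, $|\tilde\Phi(a)-\Phi(|a|)|\le e^{-pn/16}$. Let $w=\lceil pn/4\rceil$. If $|\alpha|\ge w$ and $\beta\le1/2$, then
\[
\beta^{|\alpha|}(1-\beta)^{n-|\alpha|}\le\beta^w(1-\beta)^{n-w}\le\binom nw^{-1}\le p^{pn/4}\le2^{-4m}.
\]
So $\E\tilde\Phi^2\le2^{-4m}$ by Parseval's identity. Also $\E\tilde\Phi=0$ and $|\tilde\Phi|\le1$.

Let $F(a)=\tilde\Phi(a)$ for $|a|>L$, and $F(a)=0$ otherwise. Then $|F|\le(1-p)^L+e^{-pn/16}\le2e^{-pn/16}$ and $|\E F|\le\Pr[|a|\le L]\le e^{-n/4}$. Apply Lemma~\ref{lem:period} to $F-\E F$ with $\lambda=e^{pn/16}/4$. For small $p$ we have $\lambda^2\le2^{2m}$, so the failure probability is at most $2(3/4)^m$. Outside this event,
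\begin{equation}\label{eq:far}
\Big|\sum_{y\in\cD_0}F(a+y)\Big|\le4(n+1)e^{-pn/16}+2^me^{-n/4}\qquad\text{for all }a.
\end{equation}

For $\xi\in\cD_0^\perp$, set $\Psi(a+\cD)=\sum_{y\in\cD}\chi_\xi(a+y)\tilde\Phi(a+y)$. This is positive definite by Fact~\ref{fact:pd}. At most one term has $|a+y|\le L$, and its contribution is within $e^{-pn/16}$ of $\Gamma(a+\cD)$. If there is no such term, then $\Gamma(a+\cD)=0$. The character $\chi_\xi$ is constant on cosets of $\cD_0$, so the other terms form a signed sum of $2^k$ quantities of the form \eqref{eq:far}. The total error is at most $e^{-pn/20}$ for large $n$.
\end{proof}

\section{Local distributions}\label{sec:local}

Fix $k\ge1$ and $0<\theta\le p$, and put $q=2^k$. For nonzero $z\in\F_2^k$, define
\begin{equation}\label{eq:Phi}
\Phi_z(j)=(1-p)^j\,\psi\big((1-\theta)^{j+1}\big)^{|z|}.
\end{equation}
Expanding $\psi^{|z|}$ as a power series shows that $\Phi_z$ is a $p$-mixture. Let $\cD_0\subset\cD$ be given by Theorem~\ref{thm:quot} for these mixtures, and put
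\[
V=\F_2^n/\cD_0,\qquad\bar V=\F_2^n/\cD,\qquad R=\lfloor e^{\theta n/64}\rfloor .
\]

\begin{theorem}\label{thm:local}
For large $n$ there is an $R$-round solution of volume $1/q$ on $V$ such that, for all $x\in V$ and all $a\in\F_2^n$ of weight at most $t\le L$,
\[
\Pr[X_x=X_{x+a}=1]\ge\frac1q\Big((1-\theta)^2(1-p)^t\,\psi\big((1-\theta)^{t+1}\big)^k-e^{-pn/20}\Big).
\]
\end{theorem}

We first show that a twisted version of the noise kernel of the cube is positive semidefinite on small subsets of $\bar V$. For $\xi\in\F_2^n$ and $u,v\in\bar V$, let
\[
A^\xi(u,v)=\begin{cases}\chi_\xi(\rep{u+v})\,(1-\theta)^{|u+v|}&\text{if }|u+v|\le L,\\0&\text{otherwise.}\end{cases}
\]

\begin{lemma}\label{lem:psd}
For large $n$, every $\xi$, and every $T\subseteq\bar V$ with $|T|\le R$, the restriction of $(1-\theta)A^\xi+\theta I$ to $T$ is positive semidefinite.
\end{lemma}

\begin{proof}
Let $J\subseteq[n]$ contain each coordinate independently with probability $\theta$. Write $u\sim v$ if $|u+v|\le L$ and $\rep{u+v}\cap J=\emptyset$. Let $A_J$ be the $T\times T$ matrix with entry $\chi_\xi(\rep{u+v})$ if $u\sim v$, and $0$ otherwise. Then $\E A_J$ is the restriction of $A^\xi$ to $T$.

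Call $J$ bad if some $u,v\in T$ have $L<|u+v|\le2L$ and $\rep{u+v}\cap J=\emptyset$. This has probability at most $R^2e^{-\theta L}$. If $J$ is not bad, \eqref{eq:add} shows that $\sim$ is an equivalence relation on $T$. On the class of a point $u_0$, the entries of $A_J$ equal $\chi_\xi(\rep{u+u_0})\chi_\xi(\rep{v+u_0})$, again by \eqref{eq:add}. So $A_J\succeq0$ in this case. In all cases $A_J\succeq-RI$. Therefore $\E A_J\succeq-R^3e^{-\theta L}I$, and $R^3e^{-\theta L}\le e^{-\theta n/64}\le\theta$ for large $n$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:local}]
Choose a linear map $B:\F_2^n\to\F_2^k$ that vanishes on $\cD_0$ and is bijective on $\cD/\cD_0$. Write $\bar x\in\bar V$ for the image of $x\in V$. Then $x\mapsto(\bar x,Bx)$ is a bijection from $V$ to $\bar V\times\F_2^k$. We will define a random labeling $\ell^*:T\to\F_2^k$ for every $T\subseteq\bar V$ with $|T|\le R$, consistently under restriction. We then set
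\[
X_x=1\iff\ell^*(\bar x)=Bx .
\]
Exactly one of the $q$ vertices above each point of $\bar V$ is selected. So the first two conditions of Definition~\ref{def:sdp} will hold automatically.

We start with a labeling $\ell$ that has nearly the right correlations. Draw a $k\times n$ matrix $M$ over $\F_2$ with independent columns. Each column is uniform with probability $p$ and zero otherwise. Let $\xi_1,\dots,\xi_k$ be the rows of $M+B$. Given $M$, draw independent centered Gaussian vectors $g_1,\dots,g_k\in\mathbb R^T$, where $g_i$ has covariance $(1-\theta)A^{\xi_i}+\theta I$. They exist by Lemma~\ref{lem:psd}. Let the $i$th bit of $\ell(u)$ be $1$ if $g_i(u)<0$. The covariance entries do not depend on $T$, so these distributions are consistent.

Let $u\ne v$ and $z\ne0$. If $|u+v|\le L$, put $a=\rep{u+v}$. Sheppard's formula gives
\[
\E\big[\chi_z(\ell(u)+\ell(v))\mid M\big]=\chi_z(Ba)\,\chi_z(Ma)\,\psi\big((1-\theta)^{|a|+1}\big)^{|z|},
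\]
and $\E\chi_z(Ma)=(1-p)^{|a|}$. If $|u+v|>L$, the expectation is $0$. In both cases
\[
\E\chi_z(\ell(u)+\ell(v))=\Gamma_z(u+v),
\]
where $\Gamma_z$ is the function in part 3 of Theorem~\ref{thm:quot} for $\Phi=\Phi_z$ and $\xi=B^{\mathsf T}z\in\cD_0^\perp$. Let $\Psi_z$ be its positive definite approximation.

Next we correct $\Gamma_z$ to $\Psi_z$ exactly. Put $e_z=(1-\theta)^2\theta^{-2}(\Psi_z-\Gamma_z)$. Independently of $\ell$, draw $\zeta:T\to\F_2^k$ with density
\[
1+\sum_{\{u,v\}\subseteq T,\ u\ne v}\ \sum_{z\ne0}e_z(u+v)\,\chi_z(\zeta(u)+\zeta(v))
\]
relative to the uniform distribution. The density is nonnegative for large $n$, because $R^2q\,\theta^{-2}e^{-pn/20}\to0$. Averaging over $\zeta(u)$ deletes exactly the terms involving $u$, so these distributions are consistent. They satisfy $\E\chi_z(\zeta(u)+\zeta(v))=e_z(u+v)$ for $u\ne v$.

Independently for each $u$, set $\ell^*(u)=\zeta(u)$ with probability $\theta$, and $\ell^*(u)=\ell(u)$ otherwise. The laws of $\ell$ and $\zeta$ are each invariant under adding a common constant to all labels. Hence every label is uniform, and
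\begin{equation}\label{eq:cross}
\E\big[\chi_z(\ell^*(u))\,\chi_{z'}(\ell^*(v))\big]=0\qquad\text{for }z\ne z'.
\end{equation}
Let $\Gamma_z^*(u,v)=\E\chi_z(\ell^*(u)+\ell^*(v))$. For $u\ne v$ and $z\ne0$, the mixed terms vanish by independence, so
\[
\Gamma^*_z(u,v)=(1-\theta)^2\Gamma_z(u+v)+\theta^2e_z(u+v)=(1-\theta)^2\Psi_z(u+v).
\]
On the diagonal, $\Gamma_z^*(u,u)=1\ge(1-\theta)^2\Psi_z(0)$, since $\Psi_z(0)\le1+e^{-pn/20}$. Thus each $\Gamma_z^*$ is a positive semidefinite matrix on all of $\bar V$.

Finally, $X_x=\frac1q\sum_z\chi_z(Bx)\chi_z(\ell^*(\bar x))$. By \eqref{eq:cross},
\[
\E X_xX_y=\frac1{q^2}+\frac1{q^2}\sum_{z\ne0}\chi_z(Bx)\,\chi_z(By)\,\Gamma_z^*(\bar x,\bar y).
\]
The second summand is $\mathrm{Cov}(X_x,X_y)$, so the covariance matrix is positive semidefinite. Now let $y=x+a$ with $0<|a|\le t$. Then $\rep{\bar x+\bar y}=a$, and the sign $\chi_z(Ba)$ cancels the one in $\Gamma_z$. Each term of the sum is therefore at least $(1-\theta)^2\Phi_z(t)-e^{-pn/20}$. Together with \eqref{eq:Phi} this gives the stated bound. For $a=0$ the probability is $1/q$.
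\end{proof}

\section{Integrality Gap}\label{sec:gap}

We now put the pieces together.

\begin{restated}[Restatement of Theorem~\ref{thm:main}, without the degree bound]
For all $\eps,\eta\in(0,1)$ there is a $\delta_0>0$ such that for every $\delta=2^{-k}\le\delta_0$ there are $c>0$ and infinitely many regular graphs $G$ with $\phi_G(\delta_0)\ge1-\eta$ and $\SDP_{N^c}(G,\delta)\le\eps$.
\end{restated}

\begin{proof}
Let $K=\frac4\eps\ln\frac2\eta$. Choose $p\le\eps/2$ small enough for Theorem~\ref{thm:quot}, and set
\[
\delta_0=\frac{\eta^2}{4C_1(K,p)},\qquad t=\Big\lfloor\frac\eps{2p}\Big\rfloor\ge\frac\eps{4p}.
\]
Given $k$, choose $\theta\le p$ so small that $(1-\theta)^2\psi((1-\theta)^{t+1})^k\ge1-\eps/4$. For large $n$, take $V=\F_2^n/\cD_0$ as in Section~\ref{sec:local}. Let $G$ be the graph of $t$-step lazy random walks on $V$. It has $N$ vertices with $2^{0.9n}\le N\le2^n$. Put $c=\theta/64$, so that $N^c\le R$.

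\paragraph{Completeness.}
Every edge of $G$ joins some $x$ to $x+a$ with $|a|\le t$. The solution of Theorem~\ref{thm:local} has $\Pr[X_x=1]=\delta$ and
\[
\Pr[X_x=X_{x+a}=1]\ge\delta\big((1-pt)(1-\eps/4)-e^{-pn/20}\big)\ge\delta(1-\eps).
\]
Its value is therefore at most $\eps$.

\paragraph{Soundness.}
Let $\Pi$ project onto the characters of $V$ of weight at most $Kpn$. By Fact~\ref{fact:eig}, all eigenvalues of $G$ lie in $[0,1]$, and those of the remaining characters are at most $e^{-Kpt}\le\eta/2$. By H\"older's inequality and part 2 of Theorem~\ref{thm:quot}, every $f$ satisfies
\[
\|\Pi f\|_2^2=\langle\Pi f,f\rangle\le\|\Pi f\|_4\|f\|_{4/3}\le C_1^{1/4}\|\Pi f\|_2\|f\|_{4/3}.
\]
Hence
\begin{equation}\label{eq:sound}
\langle f,Gf\rangle\le\sqrt{C_1}\,\|f\|_{4/3}^2+\tfrac\eta2\|f\|_2^2 .
\end{equation}
For $f=1_S$ with $\vol(S)\le\delta_0$, this gives $1-\phi(S)\le\sqrt{C_1\vol(S)}+\eta/2\le\eta$.
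\end{proof}

\begin{thebibliography}{GHSZ02}

\bibitem[ABS10]{ABS10}
S.~Arora, B.~Barak, and D.~Steurer, \emph{Subexponential algorithms for unique games and related problems}, FOCS 2010.

\bibitem[BBH+12]{BBH12}
B.~Barak, F.~Brand\~ao, A.~Harrow, J.~Kelner, D.~Steurer, and Y.~Zhou, \emph{Hypercontractivity, sum-of-squares proofs, and their applications}, STOC 2012.

\bibitem[BGH+15]{BGH15}
B.~Barak, P.~Gopalan, J.~H{\aa}stad, R.~Meka, P.~Raghavendra, and D.~Steurer, \emph{Making the long code shorter}, SIAM J. Comput. 44 (2015).

\bibitem[BRS11]{BRS11}
B.~Barak, P.~Raghavendra, and D.~Steurer, \emph{Rounding semidefinite programming hierarchies via global correlation}, FOCS 2011.

\bibitem[CMM09]{CMM09}
M.~Charikar, K.~Makarychev, and Y.~Makarychev, \emph{Integrality gaps for Sherali--Adams relaxations}, STOC 2009.

\bibitem[DJR+24]{DJR24}
T.~d'Orsi, C.~Jones, J.~Ruotolo, S.~Vadhan, and J.~Zhang, \emph{Sparsest cut and eigenvalue multiplicities on low degree Abelian Cayley graphs}, arXiv:2412.17115.

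\bibitem[FR01]{FR01}
E.~Friedgut and V.~R\"odl, \emph{Proof of a hypercontractive estimate via entropy}, Israel J. Math. 125 (2001).

\bibitem[Fri08]{Fri08}
J.~Friedman, \emph{A proof of Alon's second eigenvalue conjecture and related problems}, Mem. Amer. Math. Soc. 195 (2008).

\bibitem[GHSZ02]{GHSZ02}
V.~Guruswami, J.~H{\aa}stad, M.~Sudan, and D.~Zuckerman, \emph{Combinatorial bounds for list decoding}, IEEE Trans. Inform. Theory 48 (2002).

\bibitem[KS09]{KS09}
S.~Khot and R.~Saket, \emph{SDP integrality gaps with local $\ell_1$-embeddability}, FOCS 2009.

\bibitem[KW82]{KW82}
D.~Kleitman and K.~Winston, \emph{On the number of graphs without 4-cycles}, Discrete Math. 41 (1982).

\bibitem[Mon08]{Mon08}
A.~Montanari, \emph{Estimating random variables from random sparse observations}, European Trans. Telecommunications 19 (2008).

\bibitem[Ope26]{Ope26}
OpenAI, \emph{The Unique Games Theorem}, preprint, September 2026.

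\bibitem[RS09]{RS09}
P.~Raghavendra and D.~Steurer, \emph{Integrality gaps for strong SDP relaxations of unique games}, FOCS 2009.

\bibitem[RS10]{RS10}
P.~Raghavendra and D.~Steurer, \emph{Graph expansion and the unique games conjecture}, STOC 2010.

\bibitem[RS14]{RS14}
P.~Raghavendra and T.~Schramm, \emph{Gap amplification for small-set expansion via random walks}, APPROX 2014.

\bibitem[RST12]{RST12}
P.~Raghavendra, D.~Steurer, and M.~Tulsiani, \emph{Reductions between expansion problems}, CCC 2012.

\bibitem[RT12]{RT12}
P.~Raghavendra and N.~Tan, \emph{Approximating CSPs with global cardinality constraints using SDP hierarchies}, SODA 2012.

\bibitem[RVW02]{RVW02}
O.~Reingold, S.~Vadhan, and A.~Wigderson, \emph{Entropy waves, the zig-zag graph product, and new constant-degree expanders}, Ann. of Math. 155 (2002).

\end{thebibliography}

\appendix

\section{Polynomially Many Rounds Suffice}\label{app:upper}

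The following bound combines ideas of \cite{ABS10} and \cite{BRS11}. We include it to show that the relaxation of Definition~\ref{def:sdp} is strong enough to capture the subexponential algorithm.

\begin{prop}\label{prop:upper}
There is an absolute constant $C$ such that the following holds for $0<\eps<1/100$, $\delta>0$ and $N$ large in terms of $\eps$ and $\delta$. If $R\ge N^{C\eps}$ and $\SDP_R(G,\delta)\le\eps$, then $\phi_G(2\delta)\le1/2$.
\end{prop}

\begin{proof}
We use the rank--expansion tradeoff of \cite{ABS10} in the following form. There is an absolute constant $C'$ such that a regular graph with at least $N^{C'\beta}$ eigenvalues above $1-\beta$ has a set of at most $N^{1-\beta}$ vertices with expansion at most $1/2$.

Let $P$ project onto the eigenvectors with eigenvalue above $1-100\eps$, and let $r$ be its rank. By the tradeoff we may assume $r\le N^{100C'\eps}$. With $C=100C'+1$ we then have $R\ge100r+2$.

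The matrix $Y=(\E X_xX_y)$ is positive semidefinite, with $\tr Y=\delta N$ and $\tr((I-G)Y)\le\eps\delta N$. Since $I-G\succeq100\eps(I-P)$, we get $\tr((I-P)Y)\le\delta N/100$. Sample $s=100r$ vertices $x_1,\dots,x_s$ independently, choosing $x$ with probability $P_{xx}/r$. Define
\[
g(x)=\frac1s\sum_{i=1}^s\frac{r\,P_{xx_i}}{P_{x_ix_i}}\,X_{x_i}.
\]
For any real vector $X$, this is an unbiased estimate of $PX$. Averaged over the sample, $\sum_x(g(x)-X_x)^2$ is at most $X^{\mathsf T}(I-P+\frac rsI)X$. This inequality between quadratic forms can be paired with $Y$. So some fixed sample has $\sum_x\E(g(x)-X_x)^2\le\delta N/50$.

Draw the bits $\sigma$ of this sample from their local distribution, and let $S=\{x:g(x)\ge1/2\}$. Put
\[
\mathrm{err}=\sum_x\Pr[X_x\ne1_S(x)\mid\sigma],\qquad
\mathrm{cut}=\sum_{x,y}G_{xy}\Pr[X_x=1,X_y=0\mid\sigma].
\]
Their expectations are at most $0.08\,\delta N$ and $0.01\,\delta N$. So some $\sigma$ has $\mathrm{err}+\mathrm{cut}\le0.09\,\delta N$. The volume constraint gives $\big||S|-\delta N\big|\le\mathrm{err}$. The edge weight leaving $S$ is at most $\mathrm{cut}+2\,\mathrm{err}$. Hence $\vol(S)\le2\delta$ and $\phi(S)\le0.18/0.91<1/2$.
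\end{proof}

\section{Reduction to Bounded Degree}\label{app:degree}

The graph $G$ of Section~\ref{sec:gap} has degree $(2n)^t$. We lower the degree with the zig-zag product \cite{RVW02}, which completes the proof of Theorem~\ref{thm:main}.

Let $\Sigma$ index the $(2n)^t$ equally likely sequences of $t$ lazy moves, and let $a(\sigma)\in V$ be the displacement of $\sigma\in\Sigma$. By Friedman's theorem \cite{Fri08}, there is a $D=D(\eta)$ such that for large $n$ some $D$-regular graph $H$ on $\Sigma$ has $\|H-J\|\le\eta$. Here $J$ is the averaging operator. On $V\times\Sigma$, let $H$ and $J$ act on the second coordinate, and let $Q$ be the involution $(x,\sigma)\mapsto(x+a(\sigma),\sigma)$. The graph $G'=HQH$ is $D^2$-regular and has at most $N^2$ vertices.

For completeness, set $X_{(x,\sigma)}=X_x$. All three conditions of Definition~\ref{def:sdp} are preserved. A random edge of $G'$ projects to a random edge of $G$, so the value is unchanged.

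For soundness, let $S\subseteq V\times\Sigma$ have volume at most $\delta_0$. View $f=J1_S$ as a function on $V$. Since $\|HQH-JQJ\|\le2\eta$,
\[
\langle1_S,G'1_S\rangle\le\langle f,Gf\rangle+2\eta\vol(S).
\]
Averaging does not increase the $4/3$-norm or the $2$-norm, so \eqref{eq:sound} gives $\langle f,Gf\rangle\le\eta\vol(S)$. Thus $\phi_{G'}(\delta_0)\ge1-3\eta$. It remains to replace $\eta$ by $\eta/3$ and $c$ by $c/2$.

\section{Discussion of Sum-of-Squares}\label{app:sos}

Definition~\ref{def:sdp} imposes positive semidefiniteness on the covariance matrix only. The sum-of-squares hierarchy imposes it on higher moments as well, and this is enough to refute the earlier gap instances based on the noisy cube and the short code \cite{BBH12}. We do not claim that our solution survives these additional constraints, and we do not expect it to. The matrix $M$ of Section~\ref{sec:local} is shared by all vertices and has only $O(\log N)$ bits, so a modest number of labels can reveal it. Our proof of positive definiteness relies on averaging over $M$.

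Two questions remain. The first is whether sum-of-squares needs polynomial degree for a fixed $\delta$, as Hypothesis~\ref{hyp} predicts. The second is the correct exponent: the constant $c$ produced by our proof is far smaller than the $O(\eps)$ of Proposition~\ref{prop:upper}.

\end{document}
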